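\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\cod}{\operatorname{cod}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\Park}{\mathrm{Park}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\defn}[1]{\emph{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Parking Spaces and Strata]{Parking Spaces and Strata\\ of Complex Reflection Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

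\begin{abstract}
We prove the intermediate parking conjecture of Armstrong, Reiner, and Rhoades, and its Fuss extension, for all well-generated complex reflection groups: noncrossing parking functions are the fixed points of an explicit equivariant polynomial map. The proof is case-free, and it turns the Shephard--Todd formula for fixed-space dimension into a count of noncrossing partitions. The same description of the orbit space shows that every restriction of a complex reflection arrangement is $K(\pi,1)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Weyl Groups}
Let $W$ be an irreducible Weyl group with root lattice $Q$, Coxeter number $h$, and degrees $d_1,\dots,d_r$. Write $\fix(w)$ for the dimension of the fixed space of $w\in W$. Haiman observed that $w$ fixes exactly $(h+1)^{\fix(w)}$ points of $Q/(h+1)Q$ \cite{Hai}, and that the number of orbits is therefore
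\[\frac{1}{|W|}\sum_{w\in W}(h+1)^{\fix(w)}=\prod_{i=1}^r\frac{h+d_i}{d_i}.\]
This Catalan number also counts the noncrossing partitions of $W$, whose definition makes no use of $Q$.

\subsection{Complex Reflection Groups}
The evaluation above is a case of the formula
\begin{equation}\label{eq:ST}
\sum_{g\in G}q^{\fix(g)}=\prod_{i=1}^r(q+d_i-1)
\end{equation}
of Shephard--Todd and Solomon \cite{ST,Sol}, which holds for any complex reflection group $G\subset\mathrm{GL}(V)$ of rank $r$. Orlik and Solomon extended it to Galois twists \cite{OS}, and Arreche and Williams refined it in the presence of a normal reflection subgroup \cite{AW}. Most of these groups have no root lattice, and one would like to know what the formulas count.

Suppose that $G$ is irreducible and \defn{well-generated}, that is, generated by $r$ reflections. Let $h$ be its largest degree. A \defn{Coxeter element} $c\in G$ is an element with an eigenvector of eigenvalue $e^{2\pi i/h}$ that lies on no reflecting hyperplane. Put $\cod(g)=r-\fix(g)$, and let $G_g$ be the pointwise stabilizer of the fixed space $V^g$. For $k\geq1$, the \defn{$k$-noncrossing partitions} are
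\[\NC^{(k)}=\Bigl\{(c_0,\dots,c_k)\in G^{k+1}\ \Big|\ c_0\cdots c_k=c,\ \ \textstyle\sum_j\cod(c_j)=r\Bigr\}.\]
The usual definition, by reflection length, gives the same set (Remark~\ref{rem:length}).

\subsection{The Parking Conjectures}
The set $\Park^{(k)}$ of \defn{noncrossing parking functions} consists of the tuples $(gG_{c_0};c_0,\dots,c_k)$ with $g\in G$ and $(c_0,\dots,c_k)\in\NC^{(k)}$ \cite{ARR,Rho1}. The group $G$ acts on the coset. A cyclic group $C=\langle\tau\rangle$ of order $kh$ acts by
\begin{equation}\label{eq:tau}
\tau(gG_{c_0};c_0,\dots,c_k)=(gG_{c_0}b^{-1};\,bc_0b^{-1},b,c_1,\dots,c_{k-1}),\qquad b=cc_kc^{-1}.
\end{equation}
We let $\tau$ act on $V$ by the scalar $e^{-2\pi i/kh}$.

Call $\Theta:V\to V$ a \defn{parking map} if it is a $G$-equivariant polynomial map, homogeneous of degree $kh+1$, with $\Theta^{-1}(0)=\{0\}$. Its set of fixed points $V^\Theta$ is stable under $G\times C$, and has $(kh+1)^r$ elements counted with multiplicity.

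For real groups, Armstrong, Reiner, and Rhoades \cite{ARR} (for $k=1$) and Rhoades \cite{Rho1} (for all $k$) conjectured that the fixed points are distinct and that $V^\Theta\simeq\Park^{(k)}$ as $G\times C$-sets. The \emph{intermediate} form of the conjecture asks this for some $\Theta$, the \emph{generic strong} form for a general $\Theta$, and the \emph{strong} form for every $\Theta$. The \emph{weak} form asks only for the resulting character formula. The intermediate and generic strong forms were established for the classical and dihedral types, one family at a time \cite{ARR,Rho1,Rho2}.

Our first main result proves these forms in all types and extends them to complex groups. In its statement $\eu$ is the Euler vector field, and $M$ is the discriminant matrix of Lemma~\ref{lem:M}.

\begin{theorem}\label{thm:parking}
Let $G$ be an irreducible well-generated complex reflection group and let $k\geq1$.
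\begin{enumerate}[\rm(i)]
\item $\Theta_k=M^k\eu$ is a parking map with $(kh+1)^r$ distinct fixed points, and monodromy gives a $G\times C$-equivariant bijection $V^{\Theta_k}\to\Park^{(k)}$.
\item The parking maps with distinct fixed points form a nonempty Zariski-open set of equivariant maps of degree $kh+1$. Each of them satisfies $V^\Theta\simeq\Park^{(k)}$.
\end{enumerate}
\end{theorem}

This is the most that can be true: Section~\ref{sec:B3} gives a parking map of type $B_3$, with $k=1$, that has a multiple fixed point. So the strong form is false.

A \defn{flat} $X$ is an intersection of reflecting hyperplanes. We write $G_X$ and $N_G(X)$ for its pointwise and setwise stabilizers, and $\chi_X$ for the characteristic polynomial of the arrangement cut out on $X$ by the hyperplanes not containing it.

\begin{corollary}\label{cor:count}
Every subgroup $K\leq G\times C$ fixes exactly $(kh+1)^{\dim V^K}$ elements of $\Park^{(k)}$. Moreover,
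\[|\NC^{(k)}|=\prod_{i=1}^r\frac{kh+d_i}{d_i},\]
and $V^{c_0}$ lies in the orbit of a flat $X$ for exactly $\chi_X(kh+1)/[N_G(X):G_X]$ elements of $\NC^{(k)}$.
\end{corollary}

The product formula was known from the classification (see \cite{Bes}). For real groups, uniform proofs are due to Galashin, Lam, Trinh, and Williams \cite{GLTW} and, with the refinement by $X$, to Douvropoulos and Josuat-Verg\`es \cite{DJV}. We know of no earlier uniform proof for complex groups. Our arguments use well-generation only through the duality of degrees \eqref{eq:duality}. We do not treat maps of degree other than $kh+1$; see \cite{SW} for recent work on other degrees and Galois twists.

\subsection{Restrictions of Reflection Arrangements}
For a flat $X$, let $X^\circ$ be the complement in $X$ of the reflecting hyperplanes not containing $X$. Deligne's theorem \cite{Del} implies that $X^\circ$ is aspherical when $G$ is real, and Bessis completed the proof that $V^\circ$ is aspherical for every $G$ \cite{Bes}. Amend, Deligne, and R\"ohrle asked whether $X^\circ$ is always aspherical. They proved this for the infinite family and were left with eight arrangements from three exceptional groups \cite{ADR}. Our second main result answers their question.

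\begin{theorem}\label{thm:kpi1}
For every finite complex reflection group and every flat $X$, the space $X^\circ$ is a $K(\pi,1)$.
\end{theorem}

Both theorems rest on describing a point of $V/G$ by the eigenvalues of $M$, labeled by the factors of a factorization of $c$. This description goes back to Lyashko and Looijenga \cite{Loo} and is due in general to Bessis \cite[\S7]{Bes}, whose proof uses the classification. We give a case-free proof by Riemann--Roch. The new step towards Theorem~\ref{thm:parking} is to show that the vector field $M^k\eu-\eu$ vanishes exactly where all eigenvalues satisfy $u^{k+1}=u$, and that each of its zeros is simple.

The fields $M^k\eu$ are the powers of the Euler field in the Saito--Dubrovin multiplication on $V/G$ \cite{Dub}, which was extended to well-generated groups in \cite{KMS}. We construct them directly. The idea that this geometry should explain Catalan numbers and cyclic sieving is due to Bessis \cite{Bes} and was pursued by Douvropoulos \cite{Dou}. Our proof of Theorem~\ref{thm:kpi1} is not case-free, since it uses Bessis's lattice theorem. Its last step is a contraction by joins, in the spirit of \cite{CMW,Hae}.

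\subsection{Organization}
Section~\ref{sec:invariants} collects the invariant theory that we need. Section~\ref{sec:lines} describes $V/G$ by monodromy and studies the vector fields. The main results are proved in Section~\ref{sec:proofs}. Section~\ref{sec:normal} interprets the formula of Arreche and Williams in terms of noncrossing partitions, and Section~\ref{sec:examples} contains examples.

\section{Invariant Theory of Reflection Groups}\label{sec:invariants}

The facts recalled here without proof can be found in \cite{LT,OT}. Unless stated otherwise, $G$ is nontrivial, irreducible, and well-generated.

\subsection{Invariants and vector fields}
Let $f_1,\dots,f_r$ be fundamental invariants of degrees $2\leq d_1\leq\dots\leq d_r=h$. They define a finite map $f:V\to Z=\CC^r$ that identifies $Z$ with $V/G$. We give the coordinate $z_i$ on $Z$ the weight $d_i$, and write $\partial_i=\partial/\partial z_i$. By Steinberg's theorem, the fixed space of the stabilizer $G_x$ of $x\in V$ is the smallest flat containing $x$. The image of the reflecting hyperplanes is defined by a squarefree polynomial $\Delta(z)$, and $f$ is a $G$-covering over $\{\Delta\neq0\}$.

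The $G$-equivariant polynomial maps $V\to V$, viewed as invariant vector fields, form a free $\CC[Z]$-module with a homogeneous basis $\xi_1,\dots,\xi_r$. These fields descend to $Z$, where they are tangent to $\{\Delta=0\}$, and $\det(\xi_jf_i)$ is a nonzero multiple of $\Delta$. Orlik and Solomon \cite{OS} found that $G$ is well-generated exactly when the basis can be indexed so that
\begin{equation}\label{eq:duality}
\deg\xi_j=h+1-d_j.
\end{equation}
For real groups this is the classical symmetry of the exponents. By Schur's lemma only one $\xi_j$ is linear, so $d_j<h$ for $j<r$.

\subsection{Coxeter elements}
By \eqref{eq:duality}, $h$ divides exactly one $d_j$ and exactly one $\deg\xi_j-1$. The case-free criterion of Lehrer and Michel \cite{LM} then shows that Coxeter elements exist. Fix one, $c$, with an eigenvector $v\in V^\circ$ of eigenvalue $\zeta=e^{2\pi i/h}$. We have $f_j(v)=0$ for $j<r$, and we scale $v$ so that $f(v)=(0,\dots,0,-1)$. By Springer's theorem \cite{Spr}, the eigenvalues of $c$ are the $\zeta^{1-d_j}$. Hence $\cod(c)=r$, and $\zeta$ is a simple eigenvalue.

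\subsection{The discriminant matrix}
Let $M=(\xi_jf_i)_{i,j}$. We regard $M$ as the endomorphism of vector fields on $Z$ with $M\partial_j=\xi_j$. It raises weights by $h$.

\begin{lemma}[{cf.~\cite[\S2]{Bes}}]\label{lem:M}
The basis $\xi_j$ can be chosen so that $M-z_rI$ does not depend on $z_r$. Then $M\partial_r=\eu/h$.
\end{lemma}

\begin{proof}
The entry $M_{ij}$ has weight $h+d_i-d_j<2h$, so $M=z_rA+A'$ with $A$ and $A'$ independent of $z_r$. Since $\det M$ has weight $rh$, its $z_r^r$-coefficient $\det A$ is a constant. This constant is nonzero because $\Delta(f(v))\neq0$. Changing the basis by $A^{-1}$ preserves \eqref{eq:duality} and replaces $M$ by $z_rI+A'A^{-1}$. The linear field $\xi_r$ is a multiple of $\eu$, and the coefficient of $z_r$ in $\xi_rf_r$ shows that $\xi_r=\eu/h$.
\end{proof}

We fix such a basis, and call the multiset of eigenvalues of $M(z)$ the \defn{spectrum} of $z$. Since $\Delta$ is squarefree and monic in $z_r$ up to a scalar, a general point has $r$ distinct eigenvalues. The value at $x\in V$ of an invariant vector field is fixed by $G_x$, so
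\begin{equation}\label{eq:corank}
\dim\ker M(f(x))\geq\operatorname{codim}V^{G_x}.
\end{equation}

\section{Vertical Lines}\label{sec:lines}

\subsection{Monodromy}
The \defn{vertical line} through $z\in Z$ is
\[\lambda_z(u)=(z_1,\dots,z_{r-1},z_r-u),\qquad u\in\CC.\]
Since $M(\lambda_z(u))=M(z)-uI$, it meets $\{\Delta=0\}$ exactly at the spectrum of $z$.

Let $\Lambda\subset\CC$ be a finite set containing this spectrum. Loops in $\CC\setminus\Lambda$ are based at a large positive real number and composed from left to right. Any lift $\gamma$ of $\lambda_z$ to $V$ satisfies $f(u^{-1/h}\gamma(u))\to f(v)$ as $u\to\infty$. As $G_v$ is trivial, there is a unique lift $\gamma_z$ with
\[u^{-1/h}\gamma_z(u)\to v\qquad\text{as }u\to+\infty.\]
Continuation along a loop $\ell$ turns $\gamma_z$ into $\mu_z(\ell)\gamma_z$. This defines a homomorphism $\mu_z:\pi_1(\CC\setminus\Lambda)\to G$. The element $\mu_z(\ell)$ is locally constant in $(z,\ell)$ as long as $\ell$ avoids the spectrum. A large counterclockwise circle multiplies $u^{1/h}$ by $\zeta$, so its monodromy sends $v$ to $\zeta v$ and hence equals $c$.

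Given any homomorphism $\mu:\pi_1(\CC\setminus\Lambda)\to G$, let $g_\omega$ be its local monodromy around $\omega\in\Lambda$, defined up to conjugacy. Call $\mu$ \defn{noncrossing} if it sends the large circle to $c$ and $\sum_\omega\cod(g_\omega)=r$.

\begin{theorem}[{cf.~\cite[\S7]{Bes}}]\label{thm:monodromy}
The map $z\mapsto\mu_z$ is a bijection from the points with spectrum in $\Lambda$ to the noncrossing homomorphisms. For such a point:
\begin{enumerate}[\rm(i)]
\item $M(z)$ is diagonalizable, and $\omega$ has multiplicity $\cod(g_\omega)$ in the spectrum;
\item if a branch of $\gamma_z$ near $\omega$ has local monodromy $g_\omega$, then its limit at $\omega$ has stabilizer $G_{g_\omega}$.
\end{enumerate}
\end{theorem}

\begin{proof}
First let $z$ be any point of $Z$. Suppose that $\gamma$ is a multivalued holomorphic map $\CC\setminus\Lambda\to V$ with $f\circ\gamma=\lambda_z$, whose monodromy $\mu$ sends the large circle to $c$. Since $f$ is finite, a branch of $\gamma$ converges at $\omega$ to a point $x$ above $\lambda_z(\omega)$, and $g_\omega$ fixes $x$. Let $m_\omega$ be the algebraic multiplicity of $\omega$ as an eigenvalue of $M(z)$. By \eqref{eq:corank},
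\[\cod(g_\omega)\leq\operatorname{codim}V^{G_x}\leq\dim\ker(M(z)-\omega)\leq m_\omega.\]
The function $\cod$ is subadditive and $c$ is a product of conjugates of the $g_\omega$, so $\sum\cod(g_\omega)\geq r\geq\sum m_\omega$. All these inequalities are therefore equalities. It follows that the spectrum of $z$ lies in $\Lambda$, that $\mu$ is noncrossing, and that (i) and (ii) hold.

Now fix a noncrossing $\mu$. For $U=V$ or $U=V^*$, let $\mathcal E_U$ be the sheaf on $\mathbb P^1$ of multivalued holomorphic $U$-valued functions with monodromy $\mu$ that are bounded near $\Lambda\cup\{\infty\}$. Write eigenvalues on $U$ as $e^{2\pi i\alpha}$ with $0\leq\alpha<1$, and let $\age_U(g)$ be the sum of the $\alpha$ for $g$. Then $\mathcal E_U$ is a vector bundle of rank $r$. A frame near $\omega$ is given by the functions $(u-\omega)^\alpha y$, for $y$ in an eigenbasis of $g_\omega$. A frame near $\infty$ is given by the $u^{\alpha-1}y$, for $y$ in an eigenbasis of $c$; here every $\alpha$ is positive. The residue theorem gives
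\[\deg\mathcal E_U=\age_U(c)-r-\sum_\omega\age_U(g_\omega),\]
and so Riemann--Roch gives
\[\chi(\mathcal E_U)=\age_U(c)-\sum_\omega\age_U(g_\omega).\]

The $G$-invariant norm of a global section is single-valued and subharmonic, and it tends to $0$ at $\infty$. Hence $H^0(\mathcal E_U)=0$ and $\chi(\mathcal E_U)\leq0$. But $\age_V+\age_{V^*}=\cod$, so $\chi(\mathcal E_V)+\chi(\mathcal E_{V^*})=0$. We conclude that
\[H^0(\mathcal E_V)=H^1(\mathcal E_V)=0.\]

Enlarge $\mathcal E_V$ to $\mathcal E'$ by allowing growth $O(|u|^{1/h})$ at $\infty$. The smallest $\alpha$ for $c$ on $V$ is $1/h$, and it occurs only for $v$. So the enlargement just replaces the frame element $u^{1/h-1}v$ by $u^{1/h}v$, and $\mathcal E'/\mathcal E_V$ has length one. Therefore $\mathcal E'$ has a unique global section $\gamma$ with $u^{-1/h}\gamma\to v$. Any point $z$ with $\mu_z=\mu$ has $\gamma_z=\gamma$, which proves injectivity.

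For surjectivity, note that $f_j(\gamma(u))$ is single-valued, bounded near $\Lambda$, and $O(|u|^{d_j/h})$ at $\infty$. It is thus constant for $j<r$, and it is $-u$ plus a constant for $j=r$. So $f\circ\gamma=\lambda_z$ for some $z$. By the first paragraph the spectrum of $z$ lies in $\Lambda$. Hence $\gamma=\gamma_z$ and $\mu=\mu_z$.
\end{proof}

\begin{corollary}\label{cor:proper}
Only $z=0$ has spectrum $\{0,\dots,0\}$. The map sending $z$ to its spectrum is proper and has finite fibers.
\end{corollary}

\begin{proof}
There is only one noncrossing homomorphism for $\Lambda=\{0\}$. The coefficients of the characteristic polynomial of $M$ are therefore weighted homogeneous polynomials whose only common zero is the origin, and so they define a finite map.
\end{proof}

\begin{remark}\label{rem:length}
Perturbing $z$ to a general point splits $\omega$ into $m_\omega$ simple eigenvalues, and by (i) the monodromy around each of these is a reflection. So $g_\omega$ is a product of $\cod(g_\omega)$ reflections. Thus reflection length equals $\cod$ on $c$ and on each entry of an element of $\NC^{(k)}$. Reflection length is never less than $\cod$, so either function may be used to define $\NC^{(k)}$.
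\end{remark}

\subsection{Sectors}
We measure angles clockwise. Call $\theta\in\RR$ \defn{clear} for $z$ if the ray $\{\rho e^{-i\theta}\mid\rho>0\}$ misses the spectrum. For a clear angle $\theta$, let $\gamma_z^\theta(\rho)$ be the lift of $\lambda_z$ along this ray that is asymptotic to $\rho^{1/h}e^{-i\theta/h}v$. Let $x_z^\theta$ be its limit as $\rho\to0$.

Given clear angles $\theta$ and $\theta'$, continue $\gamma^\theta_z$ from angle $\theta$ to angle $\theta'$ along an arc whose radius is less than the modulus of every nonzero eigenvalue. The result is $a_z(\theta,\theta')\gamma_z^{\theta'}$ for a unique $a_z(\theta,\theta')\in G$. From the definition and the identity $\gamma_z^{\theta+2\pi}=c^{-1}\gamma_z^\theta$ we obtain
\begin{equation}\label{eq:cocycle}
\begin{gathered}
a_z(\theta,\theta')\,a_z(\theta',\theta'')=a_z(\theta,\theta''),\qquad x_z^\theta=a_z(\theta,\theta')\,x_z^{\theta'},\\
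a_z(\theta+2\pi,\theta'+2\pi)=c^{-1}a_z(\theta,\theta')\,c.
\end{gathered}
\end{equation}
Let $z'$ be the image of $z$ under the scalar $e^{-is/h}$, where $s\in\RR$. Its spectrum is $e^{-is}$ times that of $z$, and $\gamma_{z'}^\theta=e^{-is/h}\gamma_z^{\theta-s}$. Hence
\begin{equation}\label{eq:rotate}
a_{z'}(\theta,\theta')=a_z(\theta-s,\theta'-s),\qquad x_{z'}^\theta=e^{-is/h}x_z^{\theta-s}.
\end{equation}

\begin{lemma}\label{lem:sectors}
Let $\theta_0<\dots<\theta_k=\theta_0+2\pi$. Put $\omega_0=0$, and for $j\geq 1$ choose a point $\omega_j$ in the open sector between $\theta_{j-1}$ and $\theta_j$. The rule
\[c_j=a_z(\theta_{j-1},\theta_j)\quad(1\leq j\leq k),\qquad c_0=c\,(c_1\cdots c_k)^{-1}\]
is a bijection from the points $z$ with spectrum in $\{\omega_0,\dots,\omega_k\}$ to $\NC^{(k)}$. The multiplicity of $\omega_j$ is $\cod(c_j)$, and the stabilizer of $x_z^{\theta_0}$ is $G_{c_0}$.
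\end{lemma}

\begin{proof}
For $j\geq1$, the element $c_j$ is the monodromy of $\gamma_z^{\theta_{j-1}}$ around the positively oriented boundary of the $j$-th sector, truncated near $0$ and near $\infty$. Continuing $\gamma_z^{\theta_0}$ clockwise around $0$ gives $c_1\cdots c_kc^{-1}\gamma_z^{\theta_0}$, so $c_0$ is its counterclockwise monodromy around $0$. Joined to the base point along the large circle, these $k+1$ loops freely generate the fundamental group, and their product is the large circle. Now apply Theorem~\ref{thm:monodromy}.
\end{proof}

\subsection{Vector fields}
For $P\in\CC[u]$, define the polynomial vector field
\[\xi_P=P(M)\,\partial_r\]
on $Z$. If $P(0)=0$, then $\xi_P$ is a $\CC[Z]$-combination of the $\xi_j$, so it comes from an invariant vector field $\tilde\xi_P$ on $V$.

\begin{lemma}\label{lem:flow}
Near a point with distinct eigenvalues $u_1,\dots,u_r$, we have $\xi_P(u_a)=P(u_a)$ for each $a$.
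\end{lemma}

\begin{proof}
By Lemma~\ref{lem:M}, $u_a=z_r-t_a(z_1,\dots,z_{r-1})$ for a local holomorphic function $t_a$. So $\xi_j(u_a)=\sum_iM_{ij}\,\partial_iu_a$ is an affine function of $z_r$ with slope $\partial_ju_a$. It vanishes at $z_r=t_a$, because $\xi_j$ is tangent to the branch $\{u_a=0\}$ of the discriminant. Hence $\xi_j(u_a)=u_a\,\partial_ju_a$, that is, $du_a\circ M=u_a\,du_a$. The lemma follows because $\partial_ru_a=1$.
\end{proof}

\begin{lemma}\label{lem:simple}
Let $\xi$ be a germ of a holomorphic vector field that vanishes at $0\in\CC^r$. Suppose that $0$ is an isolated common zero of holomorphic germs $F_i$ such that $\xi F_i=\nu_iF_i$ for nonzero constants $\nu_i$. Then $0$ is a simple zero of $\xi$.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of the local ring $\mathcal O$, and choose $n$ such that the $F_i$ generate an ideal containing $\mathfrak m^n$. The generalized eigenspaces of the derivation $\xi$ give a $\CC$-grading of $A=\mathcal O/\mathfrak m^{n+1}$. Choose homogeneous elements $y_1,\dots,y_r$ that lift a basis of $\mathfrak m/\mathfrak m^2$. If $\xi$ is singular on $\mathfrak m/\mathfrak m^2$, then one of them, say $y_1$, has degree $0$. The graded quotient $A/(y_2,\dots,y_r)=\CC[y_1]/(y_1^{n+1})$ is then concentrated in degree $0$, so every $F_i$ vanishes in it. But $y_1^n$ lies in the ideal of the $F_i$ and does not vanish there, a contradiction.
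\end{proof}

\begin{proposition}\label{prop:zeros}
Let $P\neq0$.
\begin{enumerate}[\rm(i)]
\item $\xi_P(z)=0$ if and only if every eigenvalue of $M(z)$ is a root of $P$.
\item If $P(0)=0$, then $\tilde\xi_P(x)=0$ if and only if $\xi_P(f(x))=0$.
\item If $P$ has simple roots, then all zeros of $\xi_P$ are simple, and so are those of $\tilde\xi_P$ when $P(0)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Lemma~\ref{lem:flow}, the identity $\xi_P(\operatorname{tr}M^n)=n\sum_aP(u_a)u_a^{n-1}$ holds at general points, hence everywhere. If $\xi_P(z)=0$, these sums vanish for all $n\geq1$, and the Vandermonde determinant forces every $P(u_a)$ to be zero. Conversely, if every $P(u_a)$ is zero, then $P(M(z))=0$ because $M(z)$ is diagonalizable.

(ii) The map $f$ sends trajectories to trajectories. It has finite fibers, so a trajectory is constant exactly when its image is.

(iii) Near a simple root $\omega$ of $P$, the function
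\[\kappa_\omega(u)=(u-\omega)\exp\int_\omega^u\Bigl(\frac{P'(\omega)}{P(s)}-\frac1{s-\omega}\Bigr)ds\]
is a local coordinate satisfying $P\kappa_\omega'=P'(\omega)\kappa_\omega$. Near a zero $z^0$ of $\xi_P$, define
\[F_{\omega,n}(z)=\sum_{u_a\text{ near }\omega}\kappa_\omega(u_a)^n\qquad(1\leq n\leq r).\]
These functions are holomorphic, since they are contour integrals of $\kappa_\omega^n$ against $d\log\det(u-M(z))$. Lemma~\ref{lem:flow} gives $\xi_PF_{\omega,n}=nP'(\omega)F_{\omega,n}$. Their common zeros have the same spectrum as $z^0$, so $z^0$ is isolated among them by Corollary~\ref{cor:proper}. Now apply Lemma~\ref{lem:simple} to $\xi_P$ and the $F_{\omega,n}$, and to $\tilde\xi_P$ and the $F_{\omega,n}\circ f$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:parking}}

\begin{proof}[Proof of (i)]
By Lemma~\ref{lem:M}, $\Theta_k=M^k\eu$ is the invariant vector field $h\,\tilde\xi_{u^{k+1}}$. It is homogeneous of degree $kh+1$. If $\Theta_k(x)=0$, then $M(f(x))$ is nilpotent by Proposition~\ref{prop:zeros}, and so $x=0$ by Corollary~\ref{cor:proper}. Thus $\Theta_k$ is a parking map.

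Its fixed points are the zeros of $\Theta_k-\eu=h\,\tilde\xi_P$, where $P=u^{k+1}-u$. By Proposition~\ref{prop:zeros} they are simple, so B\'ezout's theorem shows that there are $(kh+1)^r$ of them. The same proposition shows that
\[V^{\Theta_k}=\{x\in V\mid\text{every eigenvalue of }M(f(x))\text{ satisfies }u^{k+1}=u\}.\]

Put $\theta_j=(2j+1)\pi/k$ for $j\in\ZZ$, and $\omega_j=e^{-2\pi ij/k}$ for $1\leq j\leq k$. Given $x\in V^{\Theta_k}$, let $z=f(x)$, and let $(c_0,\dots,c_k)$ be the tuple attached to $z$ by Lemma~\ref{lem:sectors}. Then $x=g\,x_z^{\theta_0}$ for a unique coset $gG_{c_0}$. By that lemma,
\[x\longmapsto(gG_{c_0};c_0,\dots,c_k)\]
is a $G$-equivariant bijection from $V^{\Theta_k}$ to $\Park^{(k)}$.

It remains to compute the image of $x'=\tau x$. Let $z'=f(x')$ have tuple $(c_0',\dots,c_k')$, and apply \eqref{eq:rotate} with $s=2\pi/k$. We get $c_j'=c_{j-1}$ for $j\geq2$. By \eqref{eq:cocycle},
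\[c_1'=a_z(\theta_{-1},\theta_0)=cc_kc^{-1}=b.\]
Since the product of the $c'_j$ is $c$, we have $c_0'=bc_0b^{-1}$. Finally,
\[x_{z'}^{\theta_0}=\tau x_z^{\theta_{-1}}=\tau b\,x_z^{\theta_0},\]
so $x'=gb^{-1}x_{z'}^{\theta_0}$. This is the action \eqref{eq:tau}.
\end{proof}

\begin{proof}[Proof of (ii)]
We follow Rhoades \cite{Rho2}. Parking maps form a Zariski-open subset of the vector space of equivariant maps of degree $kh+1$. Over this subset the fixed-point schemes form a finite flat family. So the parking maps with distinct fixed points form a Zariski-open set, which is nonempty by (i) and hence connected. Over it the sets $V^\Theta$ are the fibers of a covering space on which $G\times C$ acts. Lifting a path from $\Theta_k$ to $\Theta$ gives an equivariant bijection between the two fibers.
\end{proof}

For real $G$ we may take $\Theta_k$ to have real coefficients. Complex conjugation then shows that it does not matter whether $\tau$ acts on $V$ by $e^{-2\pi i/kh}$ or by its inverse.

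\begin{proof}[Proof of Corollary~\ref{cor:count}]
The map $\Theta_k$ commutes with $K$, so it preserves $V^K$. Its restriction to $V^K$ vanishes only at $0$ and has simple fixed points. There are therefore $(kh+1)^{\dim V^K}$ of them.

The $G$-orbits on $\Park^{(k)}$ are indexed by $\NC^{(k)}$, so Burnside's lemma and \eqref{eq:ST} give the product formula. Each flat $X$ contains $(kh+1)^{\dim X}$ fixed points, and by M\"obius inversion $X^\circ$ contains $\chi_X(kh+1)$. The group $N_G(X)/G_X$ acts freely on the latter, and its orbits correspond to the tuples with $V^{c_0}$ in the orbit of $X$.
\end{proof}

\begin{remark}
Let $P=u^{k+1}-u$ or $P=u^{k+1}-1$. The components of $\xi_P$ have leading terms of weights $kh+d_i$, and its zeros are simple. So the ring of functions on its zero set has an associated graded ring with Hilbert series $\prod_i(1-q^{kh+d_i})/(1-q^{d_i})$. Together with Lemma~\ref{lem:sectors} and \eqref{eq:rotate}, this gives case-free proofs of the two cyclic sieving phenomena for $\NC^{(k)}$, of orders $kh$ and $(k+1)h$, that were verified by classification in \cite{BR,KM}.
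\end{remark}

\subsection{Proof of Theorem~\ref{thm:kpi1}}
Let $\NC$ be the set of $a\in G$ with $\cod(a)+\cod(a^{-1}c)=r$. The \defn{dual braid monoid} $B^+$ has a generator $\ba$ for each $a\in\NC$. It has a relation $\ba\ba'=\ba''$ whenever $aa'=a''$ and $\cod(a)+\cod(a')=\cod(a'')$. Bessis proved that $B^+$ is a Garside monoid with Garside element $\bc$ \cite[\S8]{Bes}. We use the following standard consequences.
\begin{itemize}
\item $B^+$ embeds in its group of fractions $B$. This group is a lattice under the order in which $\beta\leq\beta'$ means $\beta^{-1}\beta'\in B^+$.
\item The map $a\mapsto\ba$ is a bijection from $\NC$ to the interval $[1,\bc]$, and it intertwines conjugation by $c$ with conjugation by $\bc$.
\item Left multiplications, and right multiplication by $\bc$, are lattice automorphisms.
\item There is a strictly increasing homomorphism $\deg:B\to\ZZ$ such that $\deg\ba=\cod(a)$.
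\end{itemize}

Fix $0\leq m\leq r$ and $d\geq1$. Let $Z_{m,d}$ be the set of points of $Z$ that are fixed by the scalar $e^{2\pi i/d}$ and have the eigenvalue $0$ with multiplicity exactly $m$. Let $Y\subset Z_{m,d}$ be the subset on which all nonzero eigenvalues have modulus $1$. It is compact by Corollary~\ref{cor:proper}.

\begin{lemma}\label{lem:retract}
Every map from a sphere to $Z_{m,d}$ is homotopic to a map into $Y$.
\end{lemma}

\begin{proof}
For $0<t\leq1$, let $\varphi_t$ be the homeomorphism $\rho e^{i\theta}\mapsto\rho^te^{i\theta}$ of $\CC$. By Theorem~\ref{thm:monodromy}, there is a unique point $\Phi_t(z)$ whose spectrum is the image under $\varphi_t$ of that of $z$, and whose monodromy is $\ell\mapsto\mu_z(\varphi_t^{-1}\ell)$.

We claim that $\Phi_t(z)$ is continuous in $(t,z)$. If $(t_n,z_n)\to(t,z)$, then the points $\Phi_{t_n}(z_n)$ are bounded by Corollary~\ref{cor:proper}. Any limit point has the same spectrum as $\Phi_t(z)$. It also has the same monodromy, by local constancy, so it equals $\Phi_t(z)$.

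Scalars of modulus one act on spectra and monodromy by rotating the plane, and $\varphi_t$ commutes with rotations. Hence $\Phi_t$ preserves $Z_{m,d}$.

On a compact subset of $Z_{m,d}$, the nonzero eigenvalues are bounded away from $0$ and $\infty$. By Corollary~\ref{cor:proper}, $\Phi_t$ carries such a subset into any given neighborhood of $Y$ once $t$ is small. Since $Y$ is a compact semialgebraic subset of the algebraic variety $Z_{m,d}$, it is a deformation retract of one of its neighborhoods.
\end{proof}

Put $T=2\pi h/d$. Let $\widetilde Y$ be the set of order-preserving, right-continuous functions $\beta:\RR\to B$ for which there exist $b,b'\in B$, with $\deg b=m$, such that for all $\theta$
\begin{equation}\label{eq:beta}
\beta(\theta+2\pi)\leq\beta(\theta)\bc,\qquad
\beta(\theta+2\pi)=b^{-1}\beta(\theta)\bc,\qquad
\beta(\theta+T)=b'\beta(\theta).
\end{equation}
Because $\deg$ is strictly increasing, each $\beta$ is a step function. Give $\widetilde Y$ the metric
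\[D(\beta,\beta')=\int_{\{\beta\neq\beta'\}}e^{-|\theta|}\,d\theta.\]
The group $B$ acts on $\widetilde Y$ by left multiplication. The action is isometric, and every nontrivial element moves every point by the distance $2$. So $\widetilde Y\to B\backslash\widetilde Y$ is a covering map onto a metric space.

\begin{lemma}\label{lem:cover}
The spaces $Y$ and $B\backslash\widetilde Y$ are homeomorphic.
\end{lemma}

\begin{proof}
Let $z\in Y$. For clear angles $\theta\leq\theta'\leq\theta+2\pi$, Lemma~\ref{lem:sectors} shows that $a_z(\theta,\theta')$ lies in $\NC$, and that its $\cod$ is the number of eigenvalues in the sector, counted with multiplicity. So there is a right-continuous order-preserving step function $\beta_z$, unique up to left multiplication, such that
\[\beta_z(\theta)^{-1}\beta_z(\theta')=\ba_z(\theta,\theta')\]
for all such angles. The first condition in \eqref{eq:beta} is immediate. The second is equivalent to the last identity in \eqref{eq:cocycle}, and $\deg b=r-(r-m)=m$. By \eqref{eq:rotate}, the third expresses that $z$ is fixed by $e^{2\pi i/d}$.

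Conversely, let $\beta\in\widetilde Y$. The jumps of $\beta$ in one period multiply to an element of $[1,\bc]$ of degree $r-m$. Their images in $G$, preceded by the complementary factor $c_0$, therefore form a noncrossing partition with $\cod(c_0)=m$. By Lemma~\ref{lem:sectors}, there is a unique $z$ with these labels whose nonzero eigenvalues are the points $e^{-i\theta}$ at which $\beta$ jumps. The second condition in \eqref{eq:beta} shows that $a_z$ matches the jumps of $\beta$ on all of $\RR$. The third then shows that $z\in Y$. Hence $z\mapsto B\beta_z$ is a bijection.

Let $z_n\to z$ in $Y$, and normalize $\beta_z$ and the $\beta_{z_n}$ to equal $1$ at an angle that is clear for $z$. By local constancy of monodromy, at each angle that is clear for $z$ we have $\beta_{z_n}=\beta_z$ for large $n$. So $D(\beta_{z_n},\beta_z)\to0$. A continuous bijection from a compact space to a metric space is a homeomorphism.
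\end{proof}

\begin{proposition}\label{prop:aspherical}
Every connected component of $Z_{m,d}$ is aspherical.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:retract} and~\ref{lem:cover}, it suffices to contract any compact connected set $K\subset\widetilde Y$ inside $\widetilde Y$, since spheres of dimension at least two lift to $\widetilde Y$.

If $D(\beta,\beta')$ is small enough, then $\beta$ and $\beta'$ agree at the three points $\theta$, $\theta+2\pi$, and $\theta+T$ for some $\theta\in[0,1]$. They then have the same pair $(b,b')$, and so they agree on $\theta+2\pi\ZZ$. By monotonicity,
\[\beta(\,\cdot-2\pi)\leq\beta'\leq\beta(\,\cdot+2\pi).\]
Fix $\beta_0\in K$. Since $K$ is compact and connected, the pair $(b,b')$ is constant on $K$, and there is an $s>0$ such that
\[\beta_0(\,\cdot-s)\leq\beta\leq\beta_0(\,\cdot+s)\qquad\text{for all }\beta\in K.\]

For $-s\leq t\leq s$, let $H_t(\beta)=\beta\vee\beta_0(\,\cdot+t)$ be the pointwise join. It satisfies \eqref{eq:beta} with the same $b$ and $b'$, because the multiplications appearing there are lattice automorphisms. It depends continuously on $(t,\beta)$, because\[D\bigl(H_t(\beta),H_{t'}(\beta')\bigr)\leq D(\beta,\beta')+D\bigl(\beta_0(\,\cdot+t),\beta_0(\,\cdot+t')\bigr).\]
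Finally, $H_{-s}$ is the inclusion of $K$ and $H_s$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kpi1}]
Taking products, we may assume that the group is irreducible.

Suppose first that it is well-generated, and let $X$ have codimension $m$. By Theorem~\ref{thm:monodromy}, the multiplicity of $0$ in the spectrum of $f(x)$ is $\operatorname{codim}V^{G_x}$. So $f^{-1}(Z_{m,1})$ is the disjoint union of the sets $X_1^\circ$, for $X_1$ a flat of codimension $m$, and each of these is connected and closed in the union. Thus $X^\circ$ is a covering of a component of $Z_{m,1}$, with group $N_G(X)/G_X$. Proposition~\ref{prop:aspherical} shows that it is aspherical.

By the classification, an irreducible group that is not well-generated is of one of three kinds. If it has rank two, each $X^\circ$ is a point, a copy of $\CC^\times$, or the product of $\CC^\times$ with a punctured line. If it lies in the infinite family, it has the same arrangement as a well-generated group $G(n,1,r)$. The only remaining group is $G_{31}$.

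Take $G=W(E_8)$ and a regular element $g$ of order $4$, with $i$-eigenspace $V'$. The centralizer $G'$ of $g$ acts on $V'$ as $G_{31}$, and $f$ identifies $V'/G'$ with the fixed locus of the scalar $i$ in $Z$ \cite{Spr}. The reflecting hyperplanes of $G'$ are the intersections of those of $G$ with $V'$ \cite{DL}. So if $X'$ is a flat of $G'$, then $X'^\circ=V'\cap X^\circ$ for a flat $X$ of $G$, say of codimension $m$. As above, $X'^\circ$ is a connected component of $V'\cap f^{-1}(Z_{m,4})$. It covers a component of $Z_{m,4}$, with group $N_{G'}(X')/G'_{X'}$, and so it is aspherical.
\end{proof}

\section{Normal Reflection Subgroups Revisited}\label{sec:normal}

Let $N\trianglelefteq G$ be a normal reflection subgroup. The quotient $H=G/N$ acts as a reflection group on the vector space $E=V/N$. Write $e_i^N(V)$ for the exponents of $N$, and $e_i^G(E)$ for the degrees of a homogeneous basis of $(S(V^*)\otimes E^*)^G$ over $S(V^*)^G$. Arreche and Williams \cite{AW} show that these can be indexed so that
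\begin{equation}\label{eq:AW}
\sum_{g\in G}q^{\fix_V(g)}t^{\fix_E(g)}=\prod_{i=1}^r\bigl(qt+e_i^N(V)t+e_i^G(E)\bigr).
\end{equation}

A reflection of $G$ fixes a hypersurface of $E$ pointwise, so it acts on $E$ trivially or as a reflection. The image of $G_{c_0}$ in $H$ is therefore a reflection group on $E$. Let $\delta_1(c_0),\dots,\delta_r(c_0)$ be its degrees, some of which may equal $1$.

\begin{corollary}\label{cor:normal}
With the indexing of \eqref{eq:AW},
\[\sum_{(c_0,\dots,c_k)\in\NC^{(k)}}\ \prod_{i=1}^r\frac{t+\delta_i(c_0)-1}{\delta_i(c_0)}=\frac1{|G|}\prod_{i=1}^r\Bigl(\bigl(kh+1+e_i^N(V)\bigr)t+e_i^G(E)\Bigr).\]
If $G$ is real, the number of elements of $\NC^{(k)}$ with $G_{c_0}\subset N$ is
\[\frac1{|G|}\prod_{i=1}^r\bigl(kh+1+e_i^N(V)-e_i^G(E)\bigr).\]
\end{corollary}

\begin{proof}
Take the inner product of the permutation character of $\Park^{(k)}$ with the class function $g\mapsto t^{\fix_E(g)}$. Corollary~\ref{cor:count} and \eqref{eq:AW} give the right side of the first formula. Frobenius reciprocity, together with \eqref{eq:ST} for the image of each $G_{c_0}$, gives the left side.

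If $G$ is real then so is $E$, and a nontrivial real reflection group has a degree equal to $2$. At $t=-1$ a summand is therefore $(-1)^r$ if $G_{c_0}\subset N$, and $0$ otherwise.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Symmetric Groups}
Let $G=\mathfrak S_n$ act on $\{x\in\CC^n\mid\sum x_j=0\}$. Identify $f(x)$ with the polynomial $Q(t)=\prod_j(t-x_j)$, and take $f_r=Q(0)$. The spectrum consists of the critical values of $Q$. By Lemma~\ref{lem:flow}, the field $\xi_P$ moves $Q$ in the direction of the remainder of $P(Q)$ on division by $Q'$. It follows that
\[\Theta_k(x)_j=n\bigl[Q^{k+1}/Q'\bigr]_+(x_j),\]
where $[\ \cdot\ ]_+$ denotes the polynomial part. The fixed points are the ordered lists of roots of the centered monic polynomials whose critical values satisfy $u^{k+1}=u$. For $k=1$, Lemma~\ref{lem:sectors} is the familiar correspondence between polynomials with critical values in $\{0,1\}$ and plane trees.

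\subsection{A multiple fixed point in type $B_3$}\label{sec:B3}
Let $G=W(B_3)$ and $k=1$, so that $kh+1=7$. Put $y_j=x_j^2$ and $s=y_1+y_2+y_3$, and define
\[\Theta(x)_j=x_j\,R(y_j),\qquad R(t)=t^3-s^2t+y_1^3+y_2^3+y_3^3.\]
This map is equivariant and homogeneous of degree $7$. Suppose that $\Theta(x)=0$ with $x\neq0$, so that each nonzero $y_j$ is a root of $R$. There are three cases.
\begin{itemize}
\item The $y_j$ take a single nonzero value $a$, which occurs $n\leq3$ times. Then $R(a)=(1+n-n^2)a^3\neq0$.
\item They take exactly two nonzero values $a\neq b$. Then $a^2+ab+b^2=s^2$. For $y=(a,b,0)$ this says that $ab=0$. For $y=(a,a,b)$ it says that $b=-a$, and then $R(a)=a^3\neq0$.
\item They take three nonzero values. Then $R(t)=\prod_j(t-y_j)$, so $s=0$ and $\sum_j y_j^3=-y_1y_2y_3$. But $s=0$ also gives $\sum_j y_j^3=3y_1y_2y_3$, so $y_1y_2y_3=0$.
\end{itemize}
Each case is contradictory, and so $\Theta$ is a parking map.

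At $x=(1,0,0)$ we have $R(t)=t^3-t+1$. Since $R(1)=1$, this point is fixed. Since $R(0)=1$, the second row of $d\Theta-I$ vanishes there. Hence $\Theta$ has fewer than $7^3$ fixed points, and the strong form of the parking conjecture fails.

\subsection{An exceptional example $W(F_4)\triangleright W(D_4)$}
Let $G=W(F_4)$, and let $N$ be generated by the reflections in the short roots. Here $h=12$, and by \cite{AW} we have $e^N(V)=(1,5,3,3)$ and $e^G(E)=(0,0,4,8)$. For $k=1$, the second formula of Corollary~\ref{cor:normal} gives
\[\frac{14\cdot18\cdot12\cdot8}{1152}=21.\]
Among the $105$ noncrossing partitions of type $F_4$, these are the identity, the $12$ reflections in short roots, and the $8$ elements of short type $A_2$.

\end{document}
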